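\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title[Cycles without domination and $C^r$ bounds for entropy]{Cycles without Domination and Lower Bounds for Topological Entropy in the $C^r$ Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buzzi, Crovisier and Fisher conjectured that if a saddle $p$ lies in a cycle of basic sets with no dominated splitting, then a $C^r$-small perturbation creates a horseshoe of entropy at least $\Delta(p)/r$. Here $\Delta(p)$ is the sum of the positive Lyapunov exponents of $p$ for the map or for its inverse, whichever is smaller. We prove this in every dimension and for every integer $r\ge1$, under one open condition on the basic sets. For cycles of periodic orbits, which include homoclinic tangencies and heterodimensional cycles of any coindex, the condition only asks that multipliers of equal modulus form a simple non-real pair. We deduce a lower bound for the topological and tail entropies of locally $C^r$-generic diffeomorphisms.
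\end{abstract}

\maketitle

\section{Introduction}

Topological entropy measures how fast the number of different orbit segments of a system grows with their length. For a continuous map $f$ of a compact metric space and a compact subset $Y$, let $N(Y,n,\eps)$ be the largest number of points of $Y$ any two of which are more than $\eps$ apart at some time $0\le i<n$. Then
$$
h_{top}(f,Y)=\lim_{\eps\to0}\limsup_{n\to\infty}\frac1n\log N(Y,n,\eps),
$$
and $h_{top}(f)$ is the value for the whole space.

Lyapunov exponents measure instability through the derivative. Let $M$ be a closed manifold of dimension $d\ge2$, let $r\ge1$ be an integer, and let $f\in\diff^r(M)$. The \emph{multipliers} of a point $p$ of period $\tau$ are the eigenvalues of $Df^\tau(p)$, ordered so that $|\lambda_1|\le\dots\le|\lambda_d|$. Its exponents are the numbers $\frac1\tau\log|\lambda_i|$, and we put
$$
\Delta(f,p)=\frac1\tau\min\Big\{\sum_{|\lambda_i|>1}\log|\lambda_i|,\ -\sum_{|\lambda_i|<1}\log|\lambda_i|\Big\}.
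$$
Our main result says that, when domination fails, a $C^r$-small perturbation turns the fraction $1/r$ of this number into entropy. We need some definitions to state it.

A compact invariant set has a \emph{dominated splitting of index $j$}, $0<j<d$, if its tangent bundle is a sum $E\oplus F$ of continuous invariant subbundles with $\dim E=j$ and, for some $n\ge1$, $\|Df^nu\|\le\frac12\|Df^nv\|$ for all unit vectors $u\in E(x)$, $v\in F(x)$. A \emph{basic set} is a transitive, locally maximal hyperbolic set. A \emph{horseshoe} is a basic set homeomorphic to the Cantor set. A \emph{cycle of basic sets} is a union
$$
\Gamma=\bigcup_{i\in\Z/n\Z}K_i\cup\operatorname{Orb}(x_i),\qquad x_i\in W^u(K_i)\cap W^s(K_{i+1}),
$$
where the $K_i$ are basic sets and the \emph{connections} $\operatorname{Orb}(x_i)$ are distinct orbits outside these sets. The $K_i$ may repeat and may have different stable dimensions. Buzzi, Crovisier and Fisher proposed the following.

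\begin{conjecture}[{\cite[Section 1.1]{BCF}}]
If a hyperbolic periodic point $p$ of $f\in\diff^r(M)$ lies in a cycle of basic sets with no dominated splitting of any index, then $f$ is a $C^r$-limit of diffeomorphisms having a horseshoe of entropy at least $\Delta(f,p)/r$.
\end{conjecture}

A periodic orbit has a \emph{gap at $j$} if $|\lambda_j|<|\lambda_{j+1}|$. It has a \emph{focus at $j$} if $\lambda_j=\overline{\lambda}_{j+1}\notin\R$ and no other multiplier has this modulus. We call a basic set \emph{tame} if, for each $0<j<d$, it has a dominated splitting of index $j$ or contains a periodic orbit with a focus at $j$. Tameness is an open condition. For periodic orbits it is also dense: it means that multipliers of equal modulus form a simple non-real pair.

\begin{mainthm}\label{t.main}
Let $\Gamma$ be a cycle of tame basic sets of $f\in\diff^r(M)$ with no dominated splitting of any index, and let $p\in\Gamma$ be periodic. Then every $C^r$-neighborhood of $f$ contains a diffeomorphism $g$ with a horseshoe $K$ such that
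$$
h_{top}(g,K)>\frac{\Delta(f,p)}{r}.
$$
One can take $K$ in any given neighborhood of $\Gamma$, and formed by cyclically permuted compact sets of arbitrarily small diameter.
\end{mainthm}

This proves the conjecture for tame basic sets, with no condition on the geometry of the connections. We do not prove it when the only obstacle to domination at some index is a basic set that is not tame, for instance a saddle with multipliers $\lambda$ and $-\lambda$.

The subject begins with Newhouse \cite{N}, who bent an interval of homoclinic points into a \emph{snake} to create entropy on surfaces by $C^1$-perturbation. For symplectic maps, Catalan and Tahzibi \cite{CT} obtained the smallest positive exponent in any dimension, and Catalan and Horita \cite{CH} the largest exponent of a center bundle without domination. Buzzi, Crovisier and Fisher \cite{BCF} reached the whole sum $\Delta$, still for $r=1$.

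For $r>1$, a loss of order $1/r$ at small scales is forced by Yomdin's theory \cite{Y}. On surfaces, Downarowicz and Newhouse \cite{DN} obtained the rate $\Delta/r$ from the tangencies of high order of Gonchenko, Turaev and Shilnikov (see \cite{GTS}). Related examples are in \cite{Bu,BLT}. In higher dimension, Mints \cite{M} and Mints and Turaev \cite{MT} produce tangencies of all orders, of corank one and, for bi-foci, of corank two. Gourmelon \cite{G} announced, with sketches of proofs, that lack of domination on a cycle can be made robust by a $C^r$-perturbation. His program motivated the conjecture. Section~\ref{s.types} is in its spirit, but uses none of its statements. To our knowledge the conjecture was open for $r\ge2$ and $d\ge3$, even for homoclinic tangencies.

\medskip

We now turn to generic diffeomorphisms. The \emph{tail entropy} of $g$ is
$$
h^*(g)=\lim_{\eps\to0}\sup_{x\in M}h_{top}\big(g,\{y:\operatorname{dist}(g^nx,g^ny)\le\eps\text{ for all }n\ge0\}\big).
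$$
Two saddles are \emph{homoclinically related} if the unstable manifold of each orbit has a transverse intersection with the stable manifold of the other.

\begin{mainthm}\label{t.generic}
Let $\mathcal V\subset\diff^r(M)$ be an open set on which a saddle $p_g$ depends continuously on $g$. Suppose that $p_g$ lies in a cycle as in Theorem~\ref{t.main} for a dense set of $g\in\mathcal V$. Then every $g$ in a residual subset of $\mathcal V$ satisfies
$$
h_{top}(g)\ge h^*(g)\ge\frac1r\sup\{\Delta(g,q): q\text{ homoclinically related to }p_g\}.
$$
\end{mainthm}

Section~\ref{s.prelim} contains the perturbation tools. In Section~\ref{s.bounds} we state three propositions and deduce both theorems from them. The propositions are proved in Sections~\ref{s.types}, \ref{s.flat} and~\ref{s.snake}.

\medskip

We close the introduction with an outline of the argument. The plan is that of \cite{CH}. One passes to a diagonalizable saddle with almost the same exponents. One then uses the lack of domination to align its strong invariant directions along a homoclinic orbit, so that a snake detects more than the weakest exponent. As in \cite{BCF}, our alignment is a cyclic permutation of the eigendirections. In \cite{CH} the alignment comes from Franks' lemma, the connecting lemma and the pasting lemma, which are $C^1$ tools. For $r>1$ it must also hold up to order $r$.

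We first show that one cycle yields any number of homoclinic orbits whose derivatives permute the eigendirections in prescribed ways. We then join many of these orbits into one. The times spent near the saddle are chosen so that, after rescaling, the transition converges to a product of linear and quadratic shears. Such products fill the group of volume preserving jets, and this lets us cancel exactly all the Taylor coefficients that obstruct the snake. The universality of products of H\'enon-like maps is an idea of Turaev \cite{T}, and working with products of transitions goes back to \cite{BDP}.

\section{Preliminaries}\label{s.prelim}

A \emph{perturbation} is a diffeomorphism that can be taken arbitrarily $C^r$-close to the one at hand. Continuations of saddles keep their names. We often use the Poincar\'e--Miranda theorem: a continuous map from a box in $\R^m$ to $\R^m$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two faces orthogonal to the $j$-th axis.

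\subsection{Linear perturbations}

Let $E^{\le j}$ and $E^{>j}$ be the subspaces of $\R^d$ spanned by $e_1,\dots,e_j$ and by $e_{j+1},\dots,e_d$. For $T\in GL_d(\R)$, let $m_j(T)$ be the determinant of the lower right block of size $d-j$. Thus $m_0=\det$, $m_d=1$, and $m_j(T)=0$ exactly when $TE^{>j}\cap E^{\le j}\ne\{0\}$.

By the Bruhat decomposition, $T=n^+Wn^-$, where $n^+$ and $n^-$ are upper and lower unipotent and $We_i\in\R e_{w(i)}$ for a unique permutation $w$. We call $w$ the \emph{type} of $T$. We have $m_j(T)=m_j(W)$, and this number is nonzero exactly when $w$ preserves $\{1,\dots,j\}$.

\begin{lemma}\label{l.unfold}
Suppose that $m_j(T)=0$ for all $j$ in a set $I$. There is a smooth family $T(\eta)$, for $\eta\in\R^I$ near $0$, with $T(0)$ arbitrarily close to $T$, and there are constants $c_j\ne0$, such that
$$
m_j(T(\eta))=c_j\eta_j\quad(j\in I),\qquad m_j(T(\eta))=c_j\quad(j\notin I).
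$$
When $\eta_j=0$, the space $T(\eta)E^{>j}\cap E^{\le j}$ is a line.
\end{lemma}

\begin{proof}
Let $a<b$ and $w(a)>w(b)$. Adding a small nonzero entry to $W$ in position $(w(a),b)$ gives a matrix of type $w\circ(a,b)$, as one sees by using that entry to clear its row and column. These moves generate the Bruhat order. Hence $T$ is a limit of matrices of any type obtained by deleting letters from a reduced word for $w$ in adjacent transpositions \cite[Chapter 2]{BB}. For $j\in I$ the letter $(j,j+1)$ occurs in this word, because $w$ does not preserve $\{1,\dots,j\}$. Keep one occurrence of each such letter and delete everything else. We obtain, close to $T$, a matrix
$$
b^+\prod_{j\in I}R_j(\theta_j)\ b^-,\qquad \theta_j=\pi/2.
$$
Here $b^\pm$ are upper and lower triangular, $R_j$ is the rotation in the plane of $e_j,e_{j+1}$, and the factors are in some order. Put $\eta_j=\cos\theta_j$. For $i\ne j$, the rotation $R_i$ preserves $E^{\le j}$ and $E^{>j}$ and has determinant one on each. All the assertions follow.
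\end{proof}

A matrix $L$ is \emph{standard} if it is block diagonal, each block is a real number or a multiple of a plane rotation, and the moduli increase strictly from block to block.

\begin{lemma}\label{l.absorb}
Let $L$ be standard, and let $n^+$ and $n^-$ be block upper and block lower unipotent. Then $n^-L^tn^+=\beta_tL^t\alpha_t$, where $\alpha_t,\beta_t\to Id$ as $t\to\infty$, uniformly in the rotation angles of $L$.
\end{lemma}

\begin{proof}
Write $t=a+b$ with $a,b\to\infty$. Then $n^-L^tn^+=L^aXL^b$, where $X=(L^{-a}n^-L^a)(L^bn^+L^{-b})\to Id$. Factor $X=X^+X^-$ into block upper and block lower triangular matrices tending to $Id$. Take $\beta_t=L^aX^+L^{-a}$ and $\alpha_t=L^{-b}X^-L^b$.
\end{proof}

\subsection{Connecting invariant manifolds}

Let $K$ be a basic set with a dominated splitting $E\oplus F$ of index $j$. For $x\in W^s(K)$ there is a unique $j$-dimensional subspace $E^{\le j}(x)$ whose forward iterates approach $E$. The forward iterates of any complement approach $F$. Likewise, for $x\in W^u(K)$ there is a unique subspace $E^{>j}(x)$ of dimension $d-j$ whose backward iterates approach $F$. These subspaces are nested as $j$ varies. On local stable and unstable sets they depend continuously on the point and on the diffeomorphism. These are standard consequences of the invariance of cone fields near $K$; see \cite[Appendix B]{BDV}.

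\begin{definition}
A connection $\operatorname{Orb}(x)$ between two basic sets dominated at index $j$ is \emph{$j$-degenerate} if $E^{\le j}(x)\cap E^{>j}(x)\neq\{0\}$. A cycle is \emph{obstructed at $j$} if it has a $j$-degenerate connection or a periodic orbit with a focus at $j$. It is \emph{obstructed} if this holds for all $0<j<d$.
\end{definition}

Degenerate connections are called bundle tangencies in \cite{G}. For a saddle of stable dimension $s$, an $s$-degenerate homoclinic orbit is a homoclinic tangency.

\begin{lemma}\label{l.obstructed}
A cycle of tame basic sets with no dominated splitting is obstructed.
\end{lemma}

\begin{proof}
Suppose it is not obstructed at $j$. By tameness, all its basic sets are dominated at index $j$. The complementary subspaces $E^{\le j}(x)$ and $E^{>j}(x)$ extend the splitting continuously and invariantly to the connections. The extension is dominated, since only finitely many points of the cycle lie outside any neighborhood of the basic sets. This is a contradiction.
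\end{proof}

\begin{lemma}\label{l.restore}
\emph{(a)} An obstructed cycle containing a periodic point $p$ can be perturbed, away from its basic sets, into an obstructed cycle of saddles containing $p$.

\emph{(b)} Consider finitely many connections between saddles of $f$. Every $g$ close to $f$ can be composed with a $C^\infty$ diffeomorphism, supported away from the saddles and tending to the identity as $g\to f$, so that these connections and their degeneracies are restored.
\end{lemma}

\begin{proof}
We start with (b). Choose a point $x$ on each connection and a small ball around it that meets no other point of the saddles and connections. For $g$, the relevant unstable and stable manifolds contain points $x'$ and $x''$ close to $x$. Their backward and forward orbits, respectively, do not meet the balls again. The flags $E^{>j}(x')$ and $E^{\le j}(x'')$ are close to those at $x$. In a chart, choose matrices $A',A''$ close to $Id$ such that $A'$ sends the first flag to the flag $E^{>j}(x)$, and $A''$ sends the flag $E^{\le j}(x)$ to the second. Compose $g$ with a diffeomorphism supported in the ball that sends $x'$ to $x''$ with derivative $A''A'$.

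For (a), recall that periodic points are dense in basic sets. So there are points $x',x''$ arbitrarily close to $x_i$, with close flags, on the unstable manifold of a periodic orbit of $K_i$ and on the stable manifold of a periodic orbit of $K_{i+1}$. Join them as above. Now mark $p$, the ends of the new connections, and the foci that obstruct the cycle. Inside a basic set that is not a periodic orbit, any two periodic orbits are joined by infinitely many connections. Use distinct ones to link the marked orbits into a cycle.
\end{proof}

\subsection{Linear saddles with transitions}

A saddle of period $\tau$ of a $C^\infty$ diffeomorphism $f$ is \emph{linear} if $f^\tau$ is a standard matrix $L$ in a $C^\infty$ chart centered at one of its points. It is \emph{diagonalizable} if its multipliers are real with distinct moduli. By Sternberg's theorem \cite{S}, a hyperbolic fixed point is $C^\infty$-linearizable if no multiplier is a product of two or more multipliers, repetitions allowed. This holds for a tame saddle if the logarithms of the distinct moduli are rationally independent. So, by Lemma~\ref{l.restore}(b), we may assume after a perturbation that $f$ is $C^\infty$ and that any finite family of saddles is linear. Gaps, foci, and finitely many connections with their degeneracies are kept. We do this without comment whenever a new saddle appears.

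In a linearizing chart we use a box, the product of balls in the stable space $E^s$ and in the unstable space $E^u$. On a connection from $P$ to $Q$, choose a point $x^-\in E^u$ inside the box of $P$ and a later point $x^+=f^n(x^-)\in E^s$ inside the box of $Q$. The \emph{transition} is
$$
G(z)=f^n(x^-+z)-x^+.
$$
If $P$ and $Q$ have gaps at $j$, the connection is $j$-degenerate exactly when $m_j(DG(0))=0$. The \emph{type} of a homoclinic orbit of a diagonalizable saddle is the type of $DG(0)$. It describes the relative position of two invariant flags, so it does not depend on the choices.

\begin{lemma}\label{l.independent}
Consider finitely many linear saddles, with matrices $L_P$, and distinct connections between them, with transitions $G_k$. There is a ball $B$ around $0$ with the following property. Let $L'_P$ be standard matrices close to $L_P$, with the same block sizes, and let $G'_k$ be smooth maps $C^r$-close to $G_k$ on $2B$. Then a diffeomorphism $g$, $C^r$-close to $f$, has local maps $L_P'$ and satisfies $g^{n_k}(x_k^-+z)-x_k^+=G'_k(z)$ for $z\in B$.
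\end{lemma}

\begin{proof}
We take the boxes small, so that each connection has a point $o_k$, between $x_k^-$ and $x_k^+$, outside the closures of the boxes and of their iterates during one period. First compose $f$ with a cut-off of $L_P'L_P^{-1}$ near each box. This gives the local maps and changes the transitions slightly. A small neighborhood of $o_k$ is visited once by the $k$-th connection and never by the others. A diffeomorphism close to the identity and supported there corrects the $k$-th transition to $G_k'$ on a fixed ball.
\end{proof}

From now on the times $t$ spent near a saddle are \emph{even} integers, so the real blocks of $L^t$ are positive.

\begin{lemma}\label{l.join}
\emph{(a)} Let $G_1,\dots,G_N$ be the transitions of distinct consecutive connections, and let $L_k$ be the matrix of the saddle between $G_k$ and $G_{k+1}$. If $G_k'$ is close to $G_k$, $G'_k(0)=0$, and the $t_k$ are large, then a perturbation has a connection with transition
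$$
G'_N\circ L_{N-1}^{t_{N-1}}\circ\dots\circ L_1^{t_1}\circ G'_1 .
$$

\emph{(b)} Let $G$ be the transition of a homoclinic orbit, let $G'$ be close to $G$, and let $t$ be large. For a perturbation $g$, in translated coordinates near $x^-$, we have $g^{n+t\tau}(z)=L^tG'(z)$ whenever $z$ and $L^tG'(z)$ lie in a fixed small ball.

In both cases any finite family of other connections can be kept unchanged.
\end{lemma}

\begin{proof}
For $x^+\in E^s$ and $x^-\in E^u$, the map $L^t$ sends $x^++L^{-t}x^-+z$ to $x^-+L^tx^++L^tz$. The intermediate points stay in the box if $z$ and $L^tz$ are small. Since $L^{-t}x^-$ and $L^tx^+$ tend to zero, Lemma~\ref{l.independent} lets us prescribe the maps
$$
z\mapsto G'_k\big(z-L_{k-1}^{t_{k-1}}x_{k-1}^+\big)+L_k^{-t_k}x_{k+1}^-,
$$
where undefined terms are omitted. For (b), prescribe $z\mapsto G'(z-L^tx^+)+L^{-t}x^-$.
\end{proof}

\begin{remark}\label{r.reduced}
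Write homoclinic transitions of one saddle as $G_k=n_k^+\hat G_kn_k^-$, with $n_k^\pm$ block upper and lower unipotent. By Lemma~\ref{l.absorb}, $(n_{k+1}^-)^{-1}L^t(n_k^+)^{-1}=\beta_tL^t\alpha_t$, and we can absorb $\alpha_t,\beta_t$ into the maps $G_k'$. So Lemma~\ref{l.join}(a) also realizes the transition
$$
n_N^+\circ\hat G'_N\circ L^{t_{N-1}}\circ\dots\circ L^{t_1}\circ\hat G'_1\circ n_1^-
$$
for $\hat G_k'$ close to $\hat G_k$ and fixing $0$. Similarly, (b) realizes the return map $L^t\hat G'$, in affine coordinates that converge as $t\to\infty$.

For a diagonalizable saddle we choose $n_k^\pm$ from the Bruhat decomposition of $DG_k(0)$, and we call $\hat G_k$ a \emph{reduced transition}. In particular, homoclinic orbits of types $w_1$ and $w_2$ can be joined into one of type $w_2w_1$.
\end{remark}

\begin{remark}\label{r.smale}
By the Birkhoff--Smale theorem, a transverse homoclinic orbit lies in a nearby horseshoe. So there are infinitely many transverse homoclinic orbits, and we can always pick one outside a given finite family. For the same reason, a periodic orbit obtained from a transverse homoclinic orbit by Lemma~\ref{l.join}(b), with $G'(0)=0$, is homoclinically related to the saddle.
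\end{remark}

\section{Bounds for entropy: proofs of Theorems \ref{t.main} and \ref{t.generic}}\label{s.bounds}

We call a diagonalizable saddle $q$ \emph{rich} if, for every finite list of permutations $w_1,\dots,w_N$, there are arbitrarily small perturbations for which $q$ is linear and has distinct homoclinic orbits of types $w_1,\dots,w_N$.

\begin{proposition}\label{p.rich}
Let $p$ be a periodic point of an obstructed cycle. Some perturbation has a rich saddle whose Lyapunov exponents are arbitrarily close to those of $p$.
\end{proposition}

We call a homoclinic orbit of a diagonalizable linear saddle \emph{flat} if it has a reduced transition $\hat G$ with components
\begin{equation}\label{e.flat}
(\hat G(x))_{j+1}=x_j\,g_j(x)+O(|x|^{r+1}),\qquad j\in\Z/d\Z,
\end{equation}
where the $g_j$ are polynomials and $g_j(0)\ne0$. Thus $\hat G$ permutes the coordinate hyperplanes cyclically, up to order $r$.

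\begin{proposition}\label{p.flat}
Let $q$ be a rich saddle with $|\lambda_1\cdots\lambda_d|<1$. After a perturbation, $q$ is linear and has a flat homoclinic orbit.
\end{proposition}

\begin{proposition}\label{p.snake}
Let $q$ be a diagonalizable linear saddle of $f$, with $|\lambda_1\cdots\lambda_d|<1$ and a flat homoclinic orbit, and let $\eps>0$. Some perturbation has a horseshoe of entropy greater than $\Delta(f,q)/r-\eps$, formed by cyclically permuted compact sets of diameter less than $\eps$.
\end{proposition}

We leave the proofs to the remaining sections and first deduce the theorems.

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Lemma~\ref{l.obstructed} the cycle is obstructed, and we use nothing else about it. By Lemma~\ref{l.restore}(a) we may assume that it is a cycle of saddles. Slightly increase the moduli of the unstable multipliers of $p$ and decrease those of the stable ones, so that $|\lambda_1\cdots\lambda_d|\ne1$. Restore the cycle by Lemma~\ref{l.restore}(b). The resulting map $f_0$ satisfies $\Delta(f_0,p)>\Delta(f,p)$. The statement is invariant under inversion, so we may assume that $|\lambda_1\cdots\lambda_d|<1$.

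Proposition~\ref{p.rich} gives a rich saddle $q$ that contracts volume and still has $\Delta$ greater than $\Delta(f,p)$. Both properties are open. Apply Proposition~\ref{p.flat}, and then Proposition~\ref{p.snake} with $\eps$ small. This gives the horseshoe.

Each orbit introduced in the proofs below can be chosen in an arbitrarily small neighborhood of the saddles and connections already present. So the construction stays in any given neighborhood of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.generic}]
Let $H_k(g)$ be the supremum of the entropies of the horseshoes of $g$ formed by cyclically permuted compact sets of diameter less than $1/k$, or zero if there are none. By structural stability, $H_k$ is lower semicontinuous. Hence the common continuity points of all the $H_k$ form a residual set $\mathcal R\subset\mathcal V$. The definition of tail entropy gives $h^*(g)\ge\inf_kH_k(g)$.

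Let $g\in\mathcal R$ and let $q$ be homoclinically related to $p_g$. This relation persists under perturbation. By the hypothesis and Lemmas~\ref{l.obstructed} and~\ref{l.restore}(a), there are maps $g_n\to g$ with an obstructed cycle of saddles through $p_{g_n}$. If $q$ is not in this cycle, add it by two transverse connections. The proof of Theorem~\ref{t.main} gives maps $g_n'\to g$ with $H_k(g_n')>\Delta(g_n,q)/r$. By continuity, $H_k(g)\ge\Delta(g,q)/r$ for all $k$.
\end{proof}

\section{Homoclinic orbits of prescribed type}\label{s.types}

In this section we prove Proposition~\ref{p.rich}. The perturbations in the lemmas come from Lemma~\ref{l.independent}, so each of them keeps any finite family of connections other than those being modified. We begin by collecting the degeneracies of a cycle on one orbit.

\begin{lemma}\label{l.shorten}
A cycle of linear saddles through $p$ can be perturbed into a homoclinic orbit of $p$ that is $j$-degenerate whenever the cycle is obstructed at $j$ and $p$ has a gap at $j$.
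\end{lemma}

\begin{proof}
Consider consecutive connections $P\to Q\to R$, whose transitions have derivatives $T_1,T_2$ at $0$. Let $J$ be the set of indices $j$ at which $P$ and $R$ have gaps and either $Q$ has a focus or one of the two connections is degenerate. We join the two connections into one that is $j$-degenerate for all $j\in J$. The shorter cycle is then obstructed wherever the original was, and the lemma follows by induction on the length.

Split $J=J_0\sqcup J_1\sqcup J_2$, where $J_0$ consists of the foci of $Q$ in $J$, and $m_j(T_i)=0$ for $j\in J_i$, $i=1,2$. Apply Lemma~\ref{l.unfold} to $T_i$ and $J_i$. This gives parameters $\eta_j\in[-\delta,\delta]$ for $j\in J_1\cup J_2$. For $j\in J_0$, let $\vartheta_j$ be the corresponding rotation angle of $L=L_Q$. Changing $\vartheta_j$ by $O(1/t)$, we can let $\alpha_j=t\vartheta_j$ run, modulo $2\pi$, over any given interval of length $\pi$. With $\lambda_i$ the multipliers of $Q$, put
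$$
M_j=|\lambda_{j+1}\cdots\lambda_d|^{-t}\,m_j\big(T_2(\eta)L^tT_1(\eta)\big).
$$
The minor $m_j$ is the diagonal coefficient of the $(d-j)$-th exterior power at $e_{j+1}\wedge\dots\wedge e_d$. If $j\in J_1\cup J_2$, this vector spans the dominant eigenspace of $\bigwedge^{d-j}L$. Hence, as $t\to\infty$,
$$
M_j=m_j(T_2(\eta))\,m_j(T_1(\eta))+o(1)=c\,\eta_j+o(1),\qquad c\neq0.
$$
If $j\in J_0$, the dominant space is a plane containing that vector, and the normalized power acts on it as the rotation $R(\alpha_j)$. Hence $M_j=\langle u_j(\eta),R(\alpha_j)v_j(\eta)\rangle+o(1)$. The vectors $u_j$ and $v_j$ are nonzero, since $m_j(T_2)$ and $m_j(T_1)$ are among their coordinates. Choose $\alpha_j^*$ at which the scalar product is nonzero for $\eta=0$, and then take $\delta$ small. The scalar product has opposite signs at $\alpha_j^*$ and $\alpha_j^*+\pi$.

For large $t$, the Poincar\'e--Miranda theorem gives a common zero of the $M_j$, $j\in J$. Lemma~\ref{l.join}(a) realizes the corresponding connection.
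\end{proof}

The next lemmas use the following notation. Let $G$ be the transition of a homoclinic orbit that is $j$-degenerate for $j\in I$, and let $s$ be the stable dimension of the saddle. After a perturbation, $T=DG(0)$ is the matrix $T(0)$ of Lemma~\ref{l.unfold}. We put $G_\eta=T(\eta)T^{-1}G$. We write points as $(x,y)\in E^s\oplus E^u$, with projections $\pi_s,\pi_u$.

Suppose that $s\in I$. The kernel of $\pi_uT|E^u$ is spanned by a vector $k$, and $E^s+TE^u$ is the kernel of a linear form $\ell$. Perturbing the quadratic part of $G$ and choosing the sign of $\ell$, we get $\ell(D^2G(0)(k,k))>0$. Fix $v\in E^u$ with $\ell(v)=1$, and a linear coordinate $\zeta$ on $E^u$ with $\zeta(k)=1$. The map
\begin{equation}\label{e.local}
(y,\mu)\mapsto\big(\pi_uG(0,y)-\mu v,\ \zeta(y)\big)
\end{equation}
is a local diffeomorphism at the origin. So the solutions of $\pi_uG(0,y)=\mu v$ form a curve $(y(\zeta),\mu(\zeta))$. Differentiating and applying $\ell$, we get
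\begin{equation}\label{e.fold}
\mu(0)=\mu'(0)=0,\qquad\mu''(0)>0.
\end{equation}

\begin{lemma}\label{l.transverse}
Suppose that a linear saddle has a homoclinic orbit that is $j$-degenerate for all $j$ in a set $I\ni s$. After a perturbation it has a transverse homoclinic orbit and, for each $j\in I$, a $j$-degenerate one.
\end{lemma}

\begin{proof}
Keep $\eta_j=0$ for $j\ne s$ and let $\eta=\eta_s$ vary in $[0,\delta]$. Put $F_\eta(y)=\pi_uG_\eta(0,y)$. By \eqref{e.fold}, the origin is an isolated zero of $F_0$. Take a small closed ball $B\subset E^u$, and then $\delta$, such that no $F_\eta$ vanishes on $\partial B$. A solution $(y_1,y_2)\in B\times B$ of
$$
F_\eta(y_1)=L^{-t}(x^-+y_2),\qquad
\pi_uG_\eta\big(L^t(x^++\pi_sG_\eta(0,y_1)),\,y_2\big)=0
$$
gives a homoclinic orbit that follows the original one twice. This orbit is transverse exactly when the solution is nondegenerate.

As $t\to\infty$, the system converges in $C^1$ to $F_\eta(y_1)=F_\eta(y_2)=0$. Fix $t$ large. There is then no solution on the boundary of $B\times B$, and there is a solution for $\eta=\delta$, because $DF_\delta(0)$ is invertible. Let $\eta^*$ be the least parameter in $[0,\delta]$ with a solution.

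If $\eta^*>0$, that solution is degenerate by the implicit function theorem, so the new orbit is $s$-degenerate. The original orbit is transverse and is degenerate at the other indices of $I$. If $\eta^*=0$, the original orbit has all its degeneracies, and we make the new orbit transverse by Lemma~\ref{l.independent}.
\end{proof}

The following lemma is a $C^r$ counterpart of the diagonalization step in \cite{BDP,CH}.

\begin{lemma}\label{l.diagonal}
Let $p$ be a linear saddle with a transverse homoclinic orbit. After a perturbation, $p$ is homoclinically related to another saddle that is diagonalizable and has exponents arbitrarily close to those of $p$.
\end{lemma}

\begin{proof}
Perturb the transition so that $T=n^+Zn^-$, where $n^\pm$ are block unipotent, $Z$ is block diagonal, and each $2\times2$ block of $Z$ has distinct singular values. By Remark~\ref{r.reduced} we can create a periodic orbit of period $n+t\tau$ whose derivative is conjugate to $L^tZ$.

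For each $2\times2$ block $Z_i$ there is a rotation $R$ such that $RZ_i$ is diagonal in the principal axes of $Z_i$. Change the angles of $L$ by $O(1/t)$ so that $L^t$ has these rotations. For large $t$ the multipliers are real, with distinct moduli $|\lambda_i|^te^{O(1)}$. The homoclinic relation follows from Remark~\ref{r.smale}.
\end{proof}

We now separate the degeneracies and multiply the tangencies. Part (b) below uses the ratio of the two leading exponents as a parameter, an idea familiar from the work of Gonchenko, Turaev and Shilnikov \cite{GTS}.

\begin{lemma}\label{l.split}
Let $q$ be a diagonalizable linear saddle with a transverse homoclinic orbit. Consider a homoclinic orbit that is $j$-degenerate for all $j\in I$.

\emph{(a)} If $\#I\ge2$, there are a partition $I=I_1\sqcup I_2$ into nonempty sets and a perturbation that replaces this orbit by two, degenerate at the indices of $I_1$ and of $I_2$ respectively.

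\emph{(b)} If $I=\{s\}$, a perturbation replaces it by two $s$-degenerate homoclinic orbits.
\end{lemma}

\begin{proof}
Choose another homoclinic orbit, transverse, with base points $\tilde x^-\in E^u$ and $\tilde x^+\in E^s$. By Lemma~\ref{l.independent} we may assume that none of its minors $m_j$ vanishes, and that the coordinates $\tilde x^+_s$ and $\tilde x^-_{s+1}$ are nonzero.

Near $\tilde x^+$, the manifold $W^u(q)$ contains a graph $x=\phi(y)$ with $\phi(0)=\tilde x^+$. In coordinates centered at $x^-$, its image under $L^t$ contains the graph of
$$
\phi_t(y)=L^t\phi(L^{-t}(x^-+y))=\lambda_s^t\,(\tilde x_s^+e_s+o(1)),
$$
where $o(1)$ is in the $C^2$ sense. Along this graph the subspaces $E^{>j}(\cdot)$ converge uniformly to $E^{>j}$, because the minors do not vanish. Symmetrically, in coordinates centered at $x^+$, the manifold $W^s(q)$ contains the graphs of maps
$$
\psi_{t'}(x)=\lambda_{s+1}^{-t'}\,(\tilde x^-_{s+1}e_{s+1}+o(1)),
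$$
along which the subspaces $E^{\le j}(\cdot)$ converge to $E^{\le j}$. We put $\phi_\infty=\psi_\infty=0$. These graphs and flags do not change when we modify $G$ by Lemma~\ref{l.independent}.

Let $I'=I\setminus\{s\}$, and let $\eta$ range over a small cube centered at $0$ in $\R^{I'}$. If $s\in I$, keep $\eta_s=0$ and replace $G$ by $G_{\eta,\mu}=G_\eta-\mu v$. If $s\notin I$, use $G_\eta$ and omit $\mu$. For $\kappa=(t,t')$, with $t$ and $t'$ large or infinite, the zeros of
$$
F^\kappa(y,\eta,\mu)=\pi_uG_{\eta,\mu}(\phi_t(y),y)-\psi_{t'}\big(\pi_sG_{\eta,\mu}(\phi_t(y),y)\big)
$$
give homoclinic orbits. Different $\kappa$ give different itineraries, hence different orbits. Write $\kappa_0=(\infty,\infty)$. Then $F^\kappa\to F^{\kappa_0}$ in $C^2$ as $\kappa\to\kappa_0$.

We shall select a parameter $\mu(\eta)$ and zeros of $F^{\kappa_0}$ and $F^\kappa$, for one $\kappa\ne\kappa_0$. They will be continuous in $\eta$ and will tend uniformly to $0$ as $\kappa\to\kappa_0$. Given such a selection, the $j$-degeneracy of either orbit is the vanishing of a continuous function of $\eta$. This function is $m_j(V\,DG_{\eta,\mu}\,U)$, with the derivative taken at the selected point and with matrices $U,V$ close to $Id$ that straighten the flags. It converges uniformly to $c_j\eta_j$. So the Poincar\'e--Miranda theorem gives:
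\begin{itemize}
\item[$(*)$] if each $j\in I'$ is assigned to one of the two orbits, then for some $\eta$ each orbit is degenerate at the indices assigned to it.
\end{itemize}
If $s\notin I$, the implicit function theorem provides the selection, and $(*)$ proves (a).

Assume from now on that $s\in I$. As in \eqref{e.local}, the zeros of $F^\kappa$ form, for each $\eta$, a curve $(y^\kappa(\zeta,\eta),\mu^\kappa(\zeta,\eta))$. A point of this curve is a tangency exactly when $\partial_\zeta\mu^\kappa=0$. By \eqref{e.fold}, $\mu^\kappa(\cdot,\eta)$ is uniformly convex on a small fixed interval. It has an interior minimum, whose value we call $\mu_*^\kappa(\eta)$. This value is continuous in $\eta$, and $\mu_*^{\kappa_0}=0$.

At the origin, the inverse of \eqref{e.local} has $\mu$-component with derivative $-\ell$ in the first variable. Hence $\mu^\kappa-\mu^{\kappa_0}$ equals $\ell(F^\kappa-F^{\kappa_0})$, up to a small multiple of $|F^\kappa-F^{\kappa_0}|$. So, given $\delta>0$, if the ranges of $\zeta,\eta$ are small and $t,t'$ are large,
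\begin{equation}\label{e.threshold}
\big|\mu_*^\kappa(\eta)-a\lambda_s^t-b\lambda_{s+1}^{-t'}\big|\le\delta\,(\lambda_s^t+\lambda_{s+1}^{-t'}),
\end{equation}
where $a=\tilde x_s^+\ell(Te_s)$ and $b=-\tilde x^-_{s+1}\ell(e_{s+1})$. If $s-1\notin I$, then $E^{\le s-1}+TE^{>s-1}=\R^d$. As $\ell$ vanishes on $E^s+TE^u$, this forces $a\ne0$. In the same way $b\ne0$ if $s+1\notin I$.

To prove (a), put $\mu(\eta)=\max\{0,\mu_*^\kappa(\eta)\}$. On each of the two curves, select the point with this value of $\mu$ and the larger $\zeta$. This selection has the properties required for $(*)$, and at least one of the two orbits is a tangency. If $\#I'\ge2$, assign at least one index of $I'$ to each orbit. Then $(*)$ proves (a), whichever orbit is the tangency.

If $I'=\{j\}$, take $\kappa=(t,\infty)$ when $j\ne s-1$, and $\kappa=(\infty,t')$ when $j=s-1$. By \eqref{e.threshold}, $\mu_*^\kappa(\eta)$ is nonzero and its sign does not depend on $\eta$. So the same orbit is the tangency for all $\eta$. Assign $j$ to the other orbit and apply $(*)$.

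In (b) there is no parameter $\eta$, and $ab\ne0$. Let $|\lambda_s|$ vary in a small interval $[\lambda',\lambda'']$, keeping the transitions fixed. The estimates above are uniform in this parameter. Choose $t,t'$ large with $(\lambda')^t\ll\lambda_{s+1}^{-t'}\ll(\lambda'')^t$. By \eqref{e.threshold}, the difference $\mu_*^{(t,\infty)}-\mu_*^{(\infty,t')}$ changes sign on the interval if $ab>0$. If $ab<0$, then $\mu_*^{(t,t')}-\mu_*^{\kappa_0}$ changes sign. So two minimum values coincide for some $\lambda_s$. Taking $\mu$ equal to this common value gives two tangencies.
\end{proof}

At the indices other than $s$, a degeneracy can be turned into a robust property.

\begin{lemma}\label{l.focus}
Let $q$ be a diagonalizable linear saddle with a $j$-degenerate homoclinic orbit, $j\ne s$. After a perturbation, $q$ is homoclinically related to a saddle with a focus at $j$.
\end{lemma}

\begin{proof}
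By Lemma~\ref{l.unfold} with $I=\{j\}$, we may assume that the orbit has type $(j,j+1)$. It is then transverse. In $T=n^+Wn^-$, the block of $W$ in the plane of $e_j,e_{j+1}$ is antidiagonal, with determinant $m_{j-1}(T)/m_{j+1}(T)$.

We can make this determinant positive. Indeed, suppose it is negative. For large $t$ there is a homoclinic orbit that follows the given one three times. Its transition has derivative $T_3L^tT_2L^tT_1$ with $T_i\to T$. As in Lemma~\ref{l.shorten}, its minors $m_{j\pm1}$ have the signs of $m_{j\pm1}(T)^3$, so their ratio is negative too. Perturb this orbit so that its type is the identity, and join it to the original one by Remark~\ref{r.reduced}. The result has type $(j,j+1)$ and a block of positive determinant.

Now create a periodic orbit with derivative conjugate to $L^tW$. The block gives two purely imaginary multipliers, of modulus comparable to $|\lambda_j\lambda_{j+1}|^{t/2}$. The other moduli are comparable to $|\lambda_i|^t$, $i\ne j,j+1$. For large $t$ this is a focus at $j$, and Remark~\ref{r.smale} applies.
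\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.rich}]
By Lemmas~\ref{l.restore} and~\ref{l.shorten}, we may assume that $p$ is linear and has a homoclinic orbit degenerate at every gap of $p$. One of these gaps is $s$. Lemmas~\ref{l.transverse} and~\ref{l.diagonal} give a diagonalizable saddle $q$ homoclinically related to $p$, with exponents close to those of $p$. We still have a $j$-degenerate homoclinic orbit of $p$ for each gap $j$. These orbits, together with connections from $q$ to $p$ and back, form an obstructed cycle. By Lemma~\ref{l.shorten}, $q$ acquires a homoclinic orbit that is degenerate at every index. It keeps a transverse homoclinic orbit, since this is an open property.

Repeated use of Lemma~\ref{l.split}(a) gives $d-1$ distinct homoclinic orbits of $q$, the $j$-th being $j$-degenerate. Apply Lemma~\ref{l.focus} for each $j\ne s$. We reach a diffeomorphism for which $q$ has a homoclinic tangency and a transverse homoclinic orbit, and is homoclinically related to a saddle $Q_j$ with a focus at $j$ for each $j\ne s$.

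We claim that $q$ is now rich. Repeated use of Lemma~\ref{l.split}(b) gives any number of $s$-degenerate homoclinic orbits. For $j\ne s$, Lemma~\ref{l.shorten} applied to a cycle $q\to Q_j\to q$ gives a new $j$-degenerate homoclinic orbit and keeps those already built. This can be repeated, because the focus and the homoclinic relation persist. By Lemma~\ref{l.unfold} we obtain any number of orbits of each type $(j,j+1)$. Every permutation is a nonempty product of these transpositions, so Remark~\ref{r.reduced} gives any list of types.
\end{proof}

\section{Flat homoclinic orbits}\label{s.flat}

In this section we prove Proposition~\ref{p.flat}. Let $\mathcal J$ be the Lie group of $r$-jets at $0$ of local diffeomorphisms of $\R^d$ fixing $0$. For $H\in\mathcal J$, let $\Pi(H)$ be the list, over all $j$, of the coefficients of the monomials not divisible by $x_j$ in the $j$-th component of $H$. Our aim is to solve an equation $\Pi(H)=0$.

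A \emph{letter} is a triple $(i,j,\nu)$ with $i\ne j$ and $\nu\in\{1,2\}$. It is \emph{linear} if $\nu=1$ and \emph{quadratic} if $\nu=2$. Its \emph{shear} with coefficient $b$ is
$$
S_{ij}^\nu(b)\colon x\mapsto x+b\,x_i^\nu e_j .
$$

\begin{lemma}\label{l.word}
There is a finite sequence of letters with the following property. Give the quadratic letters arbitrary nonzero coefficients. Let $\Phi(b)\in\mathcal J$ be the composition of the shears, applied in the order of the sequence, as a function of the coefficients $b$ of the linear letters. Then there is a compact set $C$ of values of $b$ such that every continuous map $C\to\mathcal J$ close enough to $\Phi$ takes a value in $\Pi^{-1}(0)$.
\end{lemma}

\begin{proof}
Let $V_k$ be the space of homogeneous divergence-free polynomial vector fields of degree $k$. Let $\mathcal J_0\subset\mathcal J$ be the connected subgroup with Lie algebra $V_1\oplus\dots\oplus V_r$. The fields $x_i\partial_j$, $i\ne j$, generate $V_1=\mathfrak{sl}_d$, and each $V_k$ is an irreducible $\mathfrak{sl}_d$-module by Pieri's rule \cite[Section 15.3]{FH}. Since $[x_2^2\partial_1,x_1^k\partial_2]\ne0$, induction on $k$ shows that the fields $x_i^\nu\partial_j$ associated with the letters generate the Lie algebra of $\mathcal J_0$.

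Among all finite products of shears, viewed as functions of all their coefficients, take one whose rank at some point is maximal. Locally its image is a submanifold. The right-invariant generators are tangent to it, since otherwise one more factor would raise the rank. So their brackets are tangent too, and the product is a submersion into $\mathcal J_0$ at that point. Move the point slightly so that all its coefficients are nonzero. Append the inverse factors, with their coefficients frozen. We obtain a product $\Psi$ that is a submersion at a point where its value is the identity.

The restriction of $\Pi$ to $\mathcal J_0$ is a submersion at the identity, because $x^a\partial_j$ is divergence-free when $x_j$ does not divide $x^a$. Hence $\Pi\circ\Psi$ maps a small closed disk of parameters homeomorphically onto a neighborhood of $0$. By Brouwer's theorem, every continuous map close to $\Pi\circ\Psi$ on this disk has a zero.

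It remains to eliminate the freedom in the quadratic coefficients. Let $D_\theta$ multiply $x_i$ by $\theta$ and $x_j$ by $\theta^{-1}$. For $a,\xi\ne0$,
$$
S_{ij}^2(\xi)=D_\theta^{-1}\circ S_{ij}^2(a)\circ D_\theta,\qquad\theta=(\xi/a)^{1/3}.
$$
Moreover $D_\theta=A(\theta)A(-1)$, where $A(\theta)=S_{ji}^1(\theta)S_{ij}^1(-\theta^{-1})S_{ji}^1(\theta)$. Make this substitution in each quadratic factor of $\Psi$. The new sequence of letters does not depend on the numbers $a$. Its linear coefficients depend continuously on the point of the disk, and we let $C$ be the set of their values.
\end{proof}

The next lemma prescribes the logarithmic sizes of a box as it travels along a chain of homoclinic orbits. Let $\chi_i=\log|\lambda_i|$ for the multipliers of $q$. Thus
$$
\chi_1<\dots<\chi_d,\qquad\chi_1<0<\chi_d,\qquad\textstyle\sum_i\chi_i<0.
$$
For a permutation $\pi$, write $\chi_\pi=(\chi_{\pi(1)},\dots,\chi_{\pi(d)})$. Put $\mathbf 1=(1,\dots,1)$ and
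$$
\mathcal C=\{\sigma\in\R^d:\ 2\sigma_a<\sigma_b\text{ for all }a,b\}.
$$
This is an open convex cone containing $-\mathbf 1$. The inequalities with $a=b$ say that all coordinates are negative.

\begin{lemma}\label{l.path}
Given a finite sequence of letters, there are permutations $\pi_1,\dots,\pi_{N-1}$, numbers $\tau_k>0$ and vertices
$$
\sigma^1=-\mathbf 1,\qquad\sigma^{k+1}=\sigma^k+\tau_k\chi_{\pi_k}\quad(1\le k<N),
$$
some of which are marked by the given letters, in order, such that:
\begin{itemize}
\item an unmarked vertex lies in $\mathcal C$;
\item a vertex marked $(i,j,1)$ lies in $\mathcal C$ and satisfies $\sigma_i>\sigma_j$;
\item a vertex marked $(i,j,2)$ satisfies $2\sigma_i=\sigma_j$, and $2\sigma_a<\sigma_b$ for $(a,b)\ne(i,j)$.
\end{itemize}
The same permutations and marks work for every vector close to $\chi$.
\end{lemma}

\begin{proof}
Suppose that the current vertex makes a small angle with $-\mathbf 1$, and that the next letter is $(i,j,\nu)$. Choose $\pi$ with $\pi(i)=d$ and $\pi(j)=1$. On the half-line $-\mathbf 1+\tau\chi_\pi$ we have
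$$
2\sigma_a-\sigma_b=-1+\tau(2\chi_{\pi(a)}-\chi_{\pi(b)}).
$$
The largest slope is $2\chi_d-\chi_1>0$, and only $(a,b)=(i,j)$ attains it. So the half-line leaves $\mathcal C$ transversally, through the interior of the face $2\sigma_i=\sigma_j$. The same holds for the parallel half-line from the current vertex. Put the marked vertex at the exit point if $\nu=2$, and slightly before it if $\nu=1$. In both cases $\sigma_i>\sigma_j$.

Next take a short step with a permutation $\pi$ such that $\pi(i)=1$. Since $2\chi_1-\chi_{\pi(j)}<0$, the new vertex lies in $\mathcal C$. Then take rounds of $d$ equal short steps, using the $d$ powers of a cyclic permutation. Each round adds a positive multiple of $-\mathbf 1$. Such translations send $\mathcal C$ into itself, so if the first round stays in $\mathcal C$, all rounds do. After enough rounds the angle with $-\mathbf 1$ is as small as we wish, and we pass to the next letter.

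If $\chi$ changes slightly, adjust successively the lengths of the steps that end at quadratic marks. This is possible by transversality. All the other conditions are open.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.flat}]
Apply Lemma~\ref{l.path} to the sequence of Lemma~\ref{l.word}. Let $\pi_0$ be the identity and let $\pi_N(i)=i+1$ modulo $d$. Since $q$ is rich, a perturbation has distinct homoclinic orbits of types $\pi_k\pi_{k-1}^{-1}$, $1\le k\le N$. We use the vertices $\sigma^k$ and the numbers $\tau_k$ that correspond to its multipliers. Let $\hat G_k$ be the reduced transitions and $W_k=D\hat G_k(0)$. By Lemma~\ref{l.independent} we may assume that all quadratic Taylor coefficients of all $\hat G_k$ are nonzero.

For a large integer $n$, choose even integers $t_k=n\tau_k+O(1)$ and put
$$
D_1=e^{-n}Id,\qquad D_{k+1}=L^{t_k}W_kD_k,\qquad H_k=D_k^{-1}W_k^{-1}\circ\hat G_k\circ D_k.
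$$
By induction, $D_ke_i=\pm e^{n\sigma_i^k+O(1)}e_{\pi_{k-1}(i)}$. The definitions also give
\begin{equation}\label{e.product}
\hat G_N\circ L^{t_{N-1}}\circ\dots\circ L^{t_1}\circ\hat G_1=W_ND_N\circ H_N\circ\dots\circ H_1\circ D_1^{-1}.
\end{equation}

The linear part of $H_k$ is the identity. For a multi-index $a$ with $|a|\ge2$, the coefficient of $x^a$ in the $l$-th component of $H_k$ is a fixed Taylor coefficient of $W_k^{-1}\hat G_k$, multiplied by
$$
\pm\exp\big(n(a\cdot\sigma^k-\sigma_l^k)+O(1)\big).
$$
By Lemma~\ref{l.path}, $a\cdot\sigma^k-\sigma^k_l$ is negative, with one exception. It is zero when $\sigma^k$ is marked $(i,j,2)$, $x^a=x_i^2$ and $l=j$. Pass to a subsequence of $n$. The $r$-jet of $H_k$ then converges to that of $S_{ij}^2(a_k)$, with $a_k\ne0$, at each quadratic mark. At every other vertex it converges to the identity.

At a vertex marked $(i,j,1)$, replace $\hat G_k$ by
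$$
\hat G_k'=\hat G_k\circ D_kS_{ij}^1(b_k)D_k^{-1},
$$
keeping all the matrices $D_k$ and $W_k$. The added factor differs from the identity by $O(e^{n(\sigma_j^k-\sigma_i^k)})$, which tends to zero uniformly for bounded $b_k$. In \eqref{e.product}, this replaces $H_k$ by $H_k\circ S_{ij}^1(b_k)$.

Let $\Phi_n(b)$ be the $r$-jet of the modified product $H_N\circ\dots\circ H_1$. It is continuous in $b$, and it converges uniformly on compact sets to the map $\Phi$ of Lemma~\ref{l.word} with quadratic coefficients $a_k$. So for large $n$ there is $b\in C$ with $\Pi(\Phi_n(b))=0$. The matrix $D_1$ is scalar, and $W_ND_N$ sends $e_i$ to a multiple of $e_{i+1}$. Therefore the modified product \eqref{e.product} has the form \eqref{e.flat}. By Remark~\ref{r.reduced}, it is a reduced transition of a homoclinic orbit, for a perturbation whose size tends to zero with $1/n$.
\end{proof}

\section{Proof of Proposition \ref{p.snake}}\label{s.snake}

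We now place a snake on the flat orbit. Because the transition is cyclic, a coordinate passes through all the stable eigendirections and then through all the unstable ones. This is why a single oscillating term detects the whole sum of exponents.

\begin{proof}[Proof of Proposition~\ref{p.snake}]
Let $\tau$ be the period of $q$, and put $\Lambda^+=\sum_{j>s}\log|\lambda_j|$ and $\Lambda^-=-\sum_{j\le s}\log|\lambda_j|$. By hypothesis $\Lambda^+<\Lambda^-$, so $\Delta(f,q)=\Lambda^+/\tau$.

Multiply the remainder in \eqref{e.flat} by a cut-off function at scale $\rho$. The product has $C^r$ norm $O(\rho)$. Subtracting it, we may assume that the remainder vanishes near $0$.

Let $t$ be large and even. Define nonzero numbers $h_j$, $j\in\Z/d\Z$, by
$$
h_d=1/t,\qquad h_{j+1}=g_j(0)\,\lambda_{j+1}^t\,h_j\quad(j\ne s).
$$
Then all $h_j$ are $O(1/t)$. Up to factors bounded away from $0$ and $\infty$, $|h_s|$ equals $e^{-\Lambda^-t}/t$, and $|h_{s+1}|\lambda_{s+1}^{-t}$ equals $e^{-\Lambda^+t}/t$. Put $N=\lfloor e^{\Lambda^+t/r}/t\rfloor$ and
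$$
\hat G'(x)=\hat G(x)+3h_{s+1}\lambda_{s+1}^{-t}\cos(Nx_d/h_d)\,e_{s+1}.
$$
The added term has $C^r$ norm $O\big(e^{-\Lambda^+t}(Nt)^r/t\big)=O(1/t)$. By Lemma~\ref{l.join}(b) and Remark~\ref{r.reduced}, there is a perturbation $g$ whose iterate $g^m$, $m=n+t\tau$, equals $L^t\hat G'$ in affine coordinates. Here $n$ is the length of the transition, which does not depend on $t$.

In the variables $z_j=x_j/h_j$, this return map $z\mapsto z'$ is
\begin{equation}\label{e.return}
z'_{j+1}=z_j+\epsilon_j(z)\quad(j\ne s),\qquad z'_{s+1}=3\cos(Nz_d)+\epsilon_s(z).
\end{equation}
On $[-1,1]^d$, the $C^1$ norm of $\epsilon_j$ is $O(1/t)$ for $j\ne s$, and that of $\epsilon_s$ is $O(e^{(\Lambda^+-\Lambda^-)t})$. All these norms tend to zero.

Let $I_a$, $a\in\mathcal A$, be the components of $\{y\in\R:|3\cos(Ny)|\le2\}$ contained in $(-\frac12,\frac12)$. There are at least $N/4$ of them. On each, $3\cos(Ny)$ has an inverse $\psi_a\colon[-2,2]\to I_a$ with $|\psi_a'|\le1/N$. Fix numbers $b_j<1$, independent of $t$, such that
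$$
\tfrac12=b_d<b_1<\dots<b_s,\qquad b_d<b_{d-1}<\dots<b_{s+1},
$$
where the second condition is void if $s+1=d$. Let $Q=\prod_j[-b_j,b_j]$.

Given $(a_k)\in\mathcal A^\Z$, a sequence $(z^k)\in Q^\Z$ is an orbit of \eqref{e.return} with $z_d^k\in I_{a_k}$ exactly when, for all $k$,
\begin{align*}
z_j^k&=z_{j-1}^{k-1}+\epsilon_{j-1}(z^{k-1})&&(1\le j\le s),\\
z_j^k&=z_{j+1}^{k+1}-\epsilon_j(z^k)&&(s<j<d),\\
z_d^k&=\psi_{a_k}\big(z_{s+1}^{k+1}-\epsilon_s(z^k)\big).
\end{align*}
For large $t$, the right-hand sides define a map from $Q^\Z$ to $(\operatorname{int}Q)^\Z$. By the choice of the $b_j$, it contracts the norm $\sup_{k,j}|z_j^k|/b_j$ by a factor $\theta<1$. So each itinerary is followed by exactly one orbit. Let $K_0$ be the maximal invariant set of \eqref{e.return} in $Q\cap\{z_d\in\bigcup_aI_a\}$. It is compact and lies in the interior of that set. The itinerary map is a continuous bijection, so it conjugates $K_0$ to the full shift on $\mathcal A$.

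To check hyperbolicity, put $|v|_s=\max_{j\le s}|v_j|/b_j$ and $|v|_u=\max_{j>s}|v_j|/b_j$. Let $v'$ be the image of a tangent vector $v$ at a point of $K_0$. Differentiating the three equations gives
$$
|v'|_s\le\theta\max\{|v|_s,|v|_u\},\qquad|v|_u\le\theta\max\{|v|_s,|v'|_u\}.
$$
Hence the cone $\{|v|_u\ge|v|_s\}$ is strictly invariant and expanded by $\theta^{-1}$. The cone $\{|v|_s\ge|v|_u\}$ has the same properties for the inverse map. So $K_0$ is a horseshoe for $g^m$.

Every orbit of $K_0$ passes near the point $o$ of Lemma~\ref{l.independent} exactly once in each return. So the sets $g^i(K_0)$, $0\le i<m$, are disjoint, and their union $K$ is a horseshoe for $g$. Their diameters are $O(1/t)$. This is clear during the transition, which has bounded length. In the linear box, stable distances are largest at the entrance and unstable distances are largest at the exit. Finally,
$$
h_{top}(g,K)\ge\frac{\log(N/4)}{n+t\tau}\ \longrightarrow\ \frac{\Lambda^+}{r\tau}=\frac{\Delta(f,q)}{r}\qquad(t\to\infty).
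$$
Taking $t$ large proves the proposition.
\end{proof}

\end{document}
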